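\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\mbC}{\mathbb C}
\newcommand{\mbQ}{\mathbb Q}
\newcommand{\mbP}{\mathbb P}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\eps}{\varepsilon}
\def\d{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sN}{\mathsf N}
\newcommand{\sE}{\mathsf E}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Quantum hierarchy for the quintuple Hodge integrals}
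\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate in all genera the integrals of five Hodge classes that appear at a point of a Calabi--Yau fivefold where up to five curves meet. The answer is the $\widehat A$-genus of a moduli space of rational curves, as M-theory predicts. The main step is to identify the quantum double ramification hierarchy of four Hodge classes of total weight zero with the commuting vertex operators of the quantum toroidal algebra of $\mathfrak{gl}_1$.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $\psi_i$ the cotangent line classes on the moduli space of stable curves $\oM_{g,n}$, by $\lambda_j$ the Chern classes of the Hodge bundle, and put
$$
\Lambda(w):=w^g-\lambda_1w^{g-1}+\ldots+(-1)^g\lambda_g.
$$
Equivariant Gromov--Witten theory is built from integrals of $\psi$-classes against products of such factors. With one factor these integrals are governed by the hierarchy of the Intermediate Long Wave (ILW) equation \cite{Bur15}. With three factors of total weight zero they are governed by the fractional Volterra hierarchy \cite{LYZZ}, and there is a closed answer, the Mari\~no--Vafa formula \cite{LLZ,OP04}.

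Here we treat five factors. Let $\eps_1+\ldots+\eps_5=0$. For a subset $I\subset\{1,\ldots,5\}$ with $n\ge1$ elements, consider the series
$$
H_I:=(\eps_1\cdots\eps_5)^{n-1}\sum_{g\ge0}\int_{\oM_{g,n}}\frac{\Lambda(\eps_1)\cdots\Lambda(\eps_5)}{\prod_{i\in I}\eps_i(\eps_i-\psi_i)}.
$$
The unstable integrals are $1$ for $I=\{i\}$ and $1/(\eps_i\eps_j(\eps_i+\eps_j))$ for $I=\{i,j\}$. The genus $g$ term is homogeneous of degree $2g+2n-2$. We write
$$
[a]:=e^{a/2}-e^{-a/2},\qquad \gamma(a):=\tfrac12\coth\tfrac a2,\qquad \gamma_i:=\gamma(\eps_i),
$$
and denote by $B_k$ and $B_k(x)$ the Bernoulli numbers and polynomials. Our main result determines all the series $H_I$.

\begin{theorem}\label{thm:main}
We have
\begin{align}
\log H_i&=-\sum_{g\ge1}\frac{B_{2g}\,\eps_i^{2g}}{2g\,(2g+1)!}\sum_{j\ne i}B_{2g+1}\Big(1+\frac{\eps_j}{\eps_i}\Big),\label{eq:one}\\
H_{12}&=H_1H_2\,\frac{[\eps_3][\eps_4][\eps_5]}{[\eps_1+\eps_2]},\notag\\
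H_{123}&=H_1H_2H_3\,[\eps_4]^2[\eps_5]^2,\notag\\
H_{1234}&=H_1\cdots H_4\,[\eps_1][\eps_2][\eps_3][\eps_4][\eps_5]^3\,(\gamma_1+\ldots+\gamma_4),\notag\\
H_{12345}&=H_1\cdots H_5\,\big([\eps_1]\cdots[\eps_5]\big)^2\Big((\gamma_1+\ldots+\gamma_5)^2-\frac14\Big).\notag
\end{align}
\end{theorem}

The theorem says that a sum over all genera can be computed in genus zero, in $K$-theory.

\begin{corollary}\label{cor:Ahat}
Let $Z$ be a smooth toric Calabi--Yau fivefold, with the action of the four-dimensional torus that preserves the volume form. Suppose that every fixed stable map of class $\beta\ne0$ sends its non-contracted components isomorphically onto distinct invariant lines, which form a tree. Then
$$
\sum_{g\ge0}\int_{[\oM_g(Z,\beta)]^{\rm vir}}1=\int_{[\oM_0(Z,\beta)]^{\rm vir}}\widehat A(T^{\rm vir}),
$$
where both sides are defined by localization.
\end{corollary}

A.~Brini and Y.~Schuler \cite{BS} conjectured that the equivariant Gromov--Witten series of a Calabi--Yau fivefold is the membrane index of N.~Nekrasov and A.~Okounkov \cite{NO}. A.~Giacchetto, R.~Pandharipande and Y.~Schuler \cite[Conjecture~1.1]{GPS} turned this into an $\widehat A$-genus formula for configurations of $n\le5$ curves. They extracted from it conjectural identities for quintuple Hodge integrals and proved them in two special regimes. Other results for restricted torus actions, and numerical tests, are in \cite{Sch,HS}. Theorem~\ref{thm:main} and Corollary~\ref{cor:Ahat} establish the $\widehat A$-genus formula with no restriction on the weights. For $n=4,5$ the curves lie in no smooth threefold, so these cases are outside the correspondences with sheaf counting on a single threefold. We do not treat multiple covers.

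As in \cite{Bur15}, the proof goes through an integrable hierarchy. Let $w_1+\ldots+w_4=0$ and $\hbar=w_1w_2w_3w_4$. A.~Buryak and P.~Rossi \cite{BR} attach to the class $\Lambda(w_1)\cdots\Lambda(w_4)$ commuting quantum Hamiltonians with a generating series $\int G(y)dx$. On the other hand, put
\begin{equation}\label{eq:X}
S(x):=\frac{[x]}x,\qquad f_i(x):=\frac{\sqrt{S(w_1x)\cdots S(w_4x)}}{S(w_ix)},\qquad X_i:=\exp\Big(\frac{f_i(\d_x)u}{w_i}\Big).
\end{equation}
Up to a rescaling of the modes, $\int X_i\,dx$ is the elliptic Macdonald operator, the first integral of motion of the quantum toroidal algebra of $\mathfrak{gl}_1$ \cite{FKSW,FHHSY}. The four operators appear together in \cite{KN}. The bracket in the next theorem is defined in Section~\ref{sec:local}.

\begin{theorem}\label{thm:hier}
There is a unique local functional $K$ in $u_x,u_{xx},\ldots$, all of whose terms have an odd number of derivatives, such that
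\begin{equation}\label{eq:conj}
e^{\{\cdot,K\}}\int G(1/w_i)\,dx=\int X_i\,dx,\qquad i=1,2,3,4.
\end{equation}
The coefficients of $K$ are polynomials in $w_1,\ldots,w_4$.
\end{theorem}

The class $\Lambda(w_1)\cdots\Lambda(w_4)$ degenerates to the class of the quantum ILW hierarchy of \cite{BR} when $w_3,w_4\to\infty$ with fixed sum, and to the class of the classical fractional Volterra hierarchy when $w_4\to0$.

Our argument has three steps. Deformation theory shows that \eqref{eq:conj} holds for some unknown Hodge class. This gives a closed formula for certain integrals of that class. The formula then forces the difference between the unknown and the true parameters to be a polynomial of negative degree. Determining a hierarchy from commutativity and a few known integrals is the method of \cite{Bur15}. The first step is a fermionic version of the resonance analysis of \cite{ZS}, and the second starts from the localization used in \cite{LLZ,OP04}.

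\subsection{Organization of the paper}
Section~\ref{sec:hier} describes the two commuting families. Section~\ref{sec:cap} relates the first of them to integrals over $\oM_{g,n}$. In Section~\ref{sec:reform} we state three propositions and derive from them all the results above. Their proofs occupy Sections~\ref{sec:p1}, \ref{sec:p2} and~\ref{sec:p3}. The Appendix contains the proof of a lemma on the form of the Hamiltonians.

\section{Quantum hierarchies}\label{sec:hier}

\subsection{Local functionals and operators}\label{sec:local}

Let $F$ be a field of characteristic zero and $\hbar\in F^*$. Let $\cA=F[[u_0,u_1,\ldots]]$, where $u_0=u$ and the completion is taken with respect to the weight $i+1$ of $u_i$. The \emph{degree} of a monomial is its number of derivatives, $\deg u_i=i$. Put
$$
\d:=\sum_i u_{i+1}\frac{\d}{\d u_i},\qquad \cA_y:=\ker(\d_u-y)=e^{yu}F[[u_1,u_2,\ldots]],\qquad \cL:=\cA/(\im\d+F).
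$$
The class of $P$ in $\cL$ is denoted by $\int P$. If $P\in\cA_y$, $y\ne0$, and $\int P=0$, then $P\in\d\cA_y$. A functional of positive degree that is killed by $\d_u$ has a density in $\cA_0$.

We regard $\cA$ as the Heisenberg vertex algebra \cite{Kac}. Thus $Q_{(n)}P$ is the residue at $x=0$ of $x^nQ(x)P(0)$, where $Q(x)=e^{x\d}Q$ and the product is computed by Wick's rule with the contraction $\hbar(x-x')^{-2}$ of $u(x)$ and $u(x')$. The operation
$$
\{P,Q\}:=\hbar^{-1}Q_{(0)}P
$$
depends only on $\int Q$ and makes $\cL$ a Lie algebra. The term with $k$ contractions carries $\hbar^{k-1}$ and raises the degree by $2k-1$. The term with $k=1$ is the classical bracket $\{P,Q\}_0=\sum_i\d^{i+1}\big(\frac{\delta Q}{\delta u}\big)\frac{\d P}{\d u_i}$.

Let $t$ be a formal variable; it will count the genus. Put $z=e^{tx}$ and
$$
u(z)=\sum_{a\in\mathbb Z}p_az^a,\qquad p_{-a}=q_a,\quad p_a=t^2\hbar a\frac{\d}{\d q_a}\quad(a>0),
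$$
with $p_0$ central. These operators act on series in $q_1,q_2,\ldots$, graded by $\deg q_a=a$. Their contraction is $\hbar t^2[t(x-x')]^{-2}=\hbar(x-x')^{-2}+\hbar k(x-x')$, where
$$
k(x)=\sum_{g\ge1}\zeta(1-2g)\,t^{2g}\frac{x^{2g-2}}{(2g-2)!}.
$$
For $P\in\cA$ define the operators
$$
\widehat P(z):={:}(\sN P)(u(z)){:},\qquad \overline P:=[z^0]\widehat P(z),\qquad \sN:=\exp\Big(\frac\hbar2\sum_{i,j}(-1)^jk^{(i+j)}(0)\frac{\d^2}{\d u_i\d u_j}\Big).
$$
The operator $\sN$ commutes with $\d$ and accounts for the difference of the two contractions. Hence, by Wick's theorem,
\begin{equation}\label{eq:wick}
[\widehat P(z),\overline Q]=t\hbar\,\widehat{\{P,Q\}}(z).
\end{equation}

\subsection{Double ramification hierarchy}

For $r_1,r_2,\ldots\in F$ consider the classes
$$
\Omega_g:=\hbar^g\exp\Big(\sum_{k\ge1}r_k\ch_{2k-1}\Big),
$$
where $\ch_j$ are the Chern characters of the Hodge bundle. The product $\Lambda(w_1)\cdots\Lambda(w_4)$ corresponds to $\hbar=w_1w_2w_3w_4$ and $r_k=-(2k-2)!\sum_iw_i^{1-2k}$.

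The double ramification cycle $\DR_g(a_0,\ldots,a_n)$ is a polynomial of degree at most $2g$ in the $a_i$ \cite{Pix,Spe}. So there is a density $G(y)=1+yu+\sum_{d\ge0}y^{d+2}G_d$, a priori depending on $t$, with
$$
\widehat G_d(z)=\sum_{2g-1+n>0}\frac{t^{2g}}{n!}\sum_{a_1,\ldots,a_n\in\mathbb Z}\Big(\int_{\DR_g(-\sum a_i,a_1,\ldots,a_n)}\psi_0^d\,\Omega_g\Big)\,{:}\prod_{i=1}^np_{a_i}z^{a_i}{:}\,.
$$
Let $D$ multiply a term of genus $g$ with $n$ fields by $2g+n$; it commutes with $\sN$. In \cite{BR} the following string equation, commutativity and recursion are proved:
\begin{equation}\label{eq:BR}
\d_uG(y)=yG(y),\qquad \Big\{\int G(y),\int G(y')\Big\}=0,\qquad \d(D-1)G(y)=y\{G(y),G_1\}.
\end{equation}

\begin{lemma}\label{lem:form}
The density $G(y)$ depends neither on $t$ nor on $u_1$. In particular, its genus $g$ part has degree exactly $2g$.
\end{lemma}

The proof is in the Appendix. We also need two known evaluations, from \cite{BSSZ} and \cite{CMW} respectively:
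\begin{gather}
G(y)|_{r=0}=\exp\big(yS(y\hbar^{1/2}\d)u\big),\label{eq:free}\\
\int_{\DR_k(a,-a)}\ch_{2k-1}=b_ka^{2k},\qquad b_k\ne0.\label{eq:bk}
\end{gather}
In the first one, $\sN$ absorbs the factor $1/S(ty\hbar^{1/2})$ of \cite{BSSZ}. In the second, $\ch_{2k-1}$ is a non-zero multiple of $\lambda_k\lambda_{k-1}$, and the formula is the dispersion law of the ILW equation.

\subsection{Vertex operators}

The next fact is known \cite{KN}; we check it in our setting.

\begin{lemma}\label{lem:comm}
If $\sum w_i=0$ and $\hbar=w_1w_2w_3w_4$, then the functionals $\int X_1,\ldots,\int X_4$ commute.
\end{lemma}
\begin{proof}
Let $\varphi_i=f_i(\d)u/w_i$ and $v=(w_1+w_2)/2$. Since $f_1f_2=S(w_3x)S(w_4x)$, Wick's rule gives
$$
X_1(x)X_2(0)=\Big(1+\frac{w_3w_4}{x^2-v^2}\Big)Y(x),\qquad Y(x):=e^{\varphi_1(x)+\varphi_2(0)},
$$
where the fraction is expanded in $1/x$. The residue is $w_3w_4(Y(v)-Y(-v))/2v$. From $[w_1\d]\varphi_1=[w_2\d]\varphi_2$ we get $Y(v)=e^{w_2\d}Y(-v)$. So the residue is a total derivative.
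\end{proof}

\section{Hodge integrals and the cap}\label{sec:cap}

From now on $p_0=0$. Fix $w\in F^*$, let $\eps$ be an indeterminate, and put $\eps':=w-\eps$, $e:=\hbar\eps\eps'/w$. Define
$$
H(y_1,\ldots,y_n):=(t^2e)^{n-1}\sum_{g\ge0}t^{2g}\int_{\oM_{g,n}}\Omega_g\frac{\Lambda(\eps)\Lambda(\eps')}{\Lambda(w)}\prod_{i=1}^n\frac{y_i^2}{1-y_i\psi_i}.
$$
The unstable integrals are $1$ and $y_1^2y_2^2/(y_1+y_2)$. Let $H^\bullet$ be the disconnected version, that is, the sum of products of the series $H$ over all set partitions of the arguments. When $\Omega_g=\Lambda(w_1)\cdots\Lambda(w_4)$ and
\begin{equation}\label{eq:dict}
w=w_4,\qquad (\eps_1,\ldots,\eps_5)=(w_1,w_2,w_3,\eps',\eps),
\end{equation}
the series $H_I$ is the value of $H$ at $t=1$ and $y_i=1/\eps_i$, $i\in I$.

Let $\cV$ be the series in $q$ with constant term $1$ defined by
\begin{equation}\label{eq:V}
\Big(\prod_{i=1}^ny_ip_{m_i}\Big)\cV\,\Big|_{q=0}=\prod_{i=1}^n\binom{y_iw}{m_i}\,H^\bullet(y_1,\ldots,y_n),\qquad y_i=\frac{m_i}\eps,\quad m_i\ge1.
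\end{equation}

\begin{lemma}\label{lem:cap}
There is an invertible degree-preserving operator $R$, equal to $1$ in degree $0$, such that:
\begin{itemize}
\item[(a)] $\log(R\cV)\in t^{-2}F[\eps][[t,q]]$;
\item[(b)] $[z^m]\widehat G(y)=y\,Rp_mR^{-1}$ for $m\ge1$ and $y=m/\eps$.
\end{itemize}
Moreover,
\begin{equation}\label{eq:pole}
\log H(1/\eps)-\frac1\eps\sum_{g\ge1}t^{2g}\int_{\DR_g(1,-1)}\Omega_g\in F[\eps][[t]].
\end{equation}
In the situation \eqref{eq:dict} the coefficients of \eqref{eq:pole} are polynomials in $\eps_1,\ldots,\eps_5$.
\end{lemma}
\begin{proof}
Let $\mbC^*$ act on $\mbP^1$ with the tangent weight $\eps$ at $0$, and give $\cO(-1)$ the weights $\eps'$ at $0$ and $w$ at $\infty$. Over the space of connected genus $g$ stable maps $f$ to $\mbP^1$ relative to $\infty$, with profile $\mu\ne\emptyset$, integrate the class
$$
t^{2g-2}\,\frac w\hbar\,\frac{\Omega_g}{\Lambda(w)}\;e\big(H^1(f^*\cO(-1))\big).
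$$
Let $\log\mathcal C$ be the sum of these integrals, weighted by $q_\mu/|\mathrm{Aut}\,\mu|$. The spaces are proper, so the coefficients are polynomial in $\eps$.

Apply relative virtual localization \cite{GV}. A vertex over $0$ contributes $t^{2g-2}e^{-1}\Omega_g\Lambda(\eps)\Lambda(\eps')/\Lambda(w)$. An edge of degree $m=y\eps$, together with its node over $0$, contributes
$$
\frac1m\cdot\frac{y^m}{m!}\prod_{k=1}^{m-1}\Big(w-\frac ky\Big)\cdot\frac{\eps\eps'}{1/y-\psi}=\binom{yw-1}{m}\frac1{1-y\psi}.
$$
Since $\hbar m\binom{yw-1}m=ey\binom{yw}m$, the loci with an unexpanded target sum up to $\cV$. On the rubber the line bundle is trivial, each component carries the class $t^{2g-2}\Omega_g/\hbar$, and a node of multiplicity $a$ gives the factor $t^2\hbar a$. Therefore $\mathcal C=R\cV$, where $R-1$ is the operator of disconnected rubber integrals with the insertion $1/(-\eps-\psi)$. Here $\psi$ is the cotangent class of the target at the divisor attached to $\mbP^1$. This proves (a).

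Add a marked point to the rubber. The dilaton equation, and the expression of $\psi$ as the boundary divisor that separates this point from the attaching divisor \cite[Section~1.5]{MP}, give
\begin{equation}\label{eq:rubber}
DR=-\eps^{-1}\mathsf hR,
\end{equation}
where $\mathsf h$ is $\overline G_1/(t^2\hbar)$ without its constant term and $D=t\d_t+\sum p_a\d_{p_a}$ is a derivation of the algebra of operators. So $b=Rp_mR^{-1}$ satisfies $(D-1)b=\eps^{-1}[b,\mathsf h]$. This equation determines $b$ from its leading term $p_m$. By \eqref{eq:wick} and \eqref{eq:BR}, the operator $y^{-1}[z^m]\widehat G(y)$ satisfies it as well. This proves (b).

In degree $1$, equation \eqref{eq:rubber} gives $R=\exp\big(-\eps^{-1}\sum t^{2g}\int_{\DR_g(1,-1)}\Omega_g\big)$, and the coefficient of $q_1$ in $\cV$ is $wH(1/\eps)/(t^2\hbar)$. So \eqref{eq:pole} is the logarithm of $t^2\hbar w^{-1}[q_1]\mathcal C$. In the situation \eqref{eq:dict} we have $\Omega_g/\Lambda(w)=\Lambda(w_1)\Lambda(w_2)\Lambda(w_3)$, which is polynomial.
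\end{proof}

\section{Reformulation of Theorems \ref{thm:main} and \ref{thm:hier}}\label{sec:reform}

Throughout, $\sum w_i=0$ and $\hbar=w_1w_2w_3w_4$. A \emph{gauge} is an element $K\in\cA_0$ whose terms have odd degree at least $3$.

\begin{proposition}\label{pr:1}
Let $F=\mbQ(w_1,w_2)((\kappa))$, $w_3=\kappa-w_1$ and $w_4=-\kappa-w_2$. Then \eqref{eq:conj} holds for some $r_1,r_2,\ldots\in F$ and some gauge $K$.
\end{proposition}

Let $P^\eps$ be the result of the substitution $u_1\mapsto u_1-\eps t$ in $P$. For $P\in\cA_y$ and $m=y\eps$ put $P[m]:=[z^m]\widehat{P^\eps}(z)$. Since $(\d P)^\eps=(\d-\eps ty)P^\eps$, this operator depends only on $\int P$.

\begin{proposition}\label{pr:2}
Let $F$ be arbitrary, $w_i\in F^*$, and suppose that \eqref{eq:conj} holds for some $r_k$ and some gauge $K$. Put $w=w_4$, $G'(y)=e^{\{\cdot,K\}}G(y)$ and
$$
\Psi:=\exp\Big(\sum_{a\ge1}\frac{(-1)^{a-1}w\,q_a}{t^2\hbar a^2f_4(ta)}\Big),\qquad \Psi':=\Big(1+\frac{f_4(t)}wq_1\Big)\Psi.
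$$
Let $m_1,\ldots,m_n\ge1$, $y_i=m_i/\eps$ and $B=\prod_i\binom{y_iw}{m_i}^{-1}G'(y_i)[m_i]$. Then
$$
B\Psi\big|_{q=0}=H^\bullet(y_1,\ldots,y_n),\qquad B\Psi'\big|_{q=0}=\frac{H^\bullet(y_1,\ldots,y_n,1/\eps')}{H(1/\eps')}.
$$
\end{proposition}

For the third statement take positive integers $m_1,m_2,m_3$ and $\eps>0$, put $w_i=\eps/m_i$ for $i\le3$, and use the notation \eqref{eq:dict}. For $\{i,j,k\}=\{1,2,3\}$ with $i<j$ let
$$
\omega_i(z):=z^{-m_i}\exp\Big(\sum_{a\ge1}\frac{(-1)^{a-1}[aw_4]}{a[aw_i]}z^a\Big),\qquad \Gamma_{ij}:=\exp\Big(\sum_{a\ge1}\frac{[aw_k][aw_4]}a\frac{z_i^a}{z_j^a}\Big).
$$
Let $\alpha^2=\beta^2=0$, and let $\CT$ denote the constant term. For $J\subset\{1,2,3\}$ put
$$
\langle\phi\rangle_J:=\CT\Big(\phi\prod_{i\in J}\frac{\omega_i(z_i)}{\CT\omega_i}\Big(1+\frac{\alpha z_i}{[w_i]}\Big)\Big(1+\frac\beta{[w_i]z_i}\Big)\Big).
$$

\begin{proposition}\label{pr:3}
With $\sigma=\gamma_1+\gamma_2+\gamma_3$ we have
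\begin{multline*}
\langle\Gamma_{12}\Gamma_{13}\Gamma_{23}-\Gamma_{12}-\Gamma_{13}-\Gamma_{23}+2\rangle_{123}\\
=[\eps_4]^2[\eps_5]^2\Big(1+\alpha\frac{[\eps_5]}{[\eps_4]}(\sigma+\gamma_4)+\beta\frac{[\eps_4]}{[\eps_5]}(\sigma+\gamma_5)+\alpha\beta\Big((\sigma+\gamma_4+\gamma_5)^2-\frac14\Big)\Big).
\end{multline*}
\end{proposition}

We now derive the results of the introduction from these propositions.

\subsection{One marked point}

Take $r_k$ and $K$ from Proposition~\ref{pr:1}. Apply Proposition~\ref{pr:2} with $n=1$ and specialize $\eps=mw_1$. Then $G'(1/w_1)[m]=[z^m]\widehat X_1(z)$. For a series $\phi(x)$ put $\{\phi\}_\zeta:=\sum_{g\ge1}\zeta(1-2g)t^{2g}[x^{2g}]\phi$. Then
$$
\log S(ta)=-\{\cosh ax\}_\zeta,\qquad \sN X_1=CX_1,\qquad \log C=\frac12\Big\{\frac{[w_2x][w_3x][w_4x]}{[w_1x]}\Big\}_\zeta.
$$
By the $q$-binomial theorem,
$$
[z^m]\widehat X_1(z)\Psi\big|_{q=0}=C\,[z^m]\exp\Big(\sum_{a\ge1}\frac{(-1)^{a-1}[taw_4]}{a[taw_1]}z^a\Big)=C\prod_{k=1}^m\frac{[t(w_4-(k-1)w_1)]}{[tkw_1]}.
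$$
Divide by $\binom{w_4/w_1}m$ and take the logarithm. The sums of hyperbolic cosines telescope. Using $[w_2][w_3][w_4]=\sum_{j=2}^4[2w_j+w_1]-[w_1]$, we obtain, in the notation \eqref{eq:dict},
\begin{equation}\label{eq:onezeta}
\log H(1/w_1)=\Big\{\sum_{j=2}^5\frac{\sinh(\eps_j+\eps_1/2)x}{[\eps_1x]}\Big\}_\zeta.
\end{equation}
The coefficients of both sides are polynomials in $\eps$, and $m$ is arbitrary, so \eqref{eq:onezeta} holds identically in $\eps$. For $t=1$ its right-hand side is that of \eqref{eq:one}.

\subsection{Proof of Theorem \ref{thm:hier}}

Let $r_k+\delta_k$ be the parameters from Proposition~\ref{pr:1}, where $r_k$ are those of $\Lambda(w_1)\cdots\Lambda(w_4)$. Suppose that $\delta_k$ is the first non-zero difference. The class $\ch_{2j-1}$ vanishes in genus less than $j$. So the series $\log H(1/w_1)$ for the two sets of parameters agree below genus $k$, and in genus $k$ they differ by $\delta_kI_k/w_1$, where
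$$
I_k:=\int_{\oM_{k,1}}\ch_{2k-1}\frac{\Lambda(\eps_1)\cdots\Lambda(\eps_5)}{w_1-\psi}.
$$
One of the two series is \eqref{eq:onezeta}. The other is described by \eqref{eq:pole}, after a permutation of the $\eps_i$. After multiplication by $w_1$, the genus $k$ terms of both are polynomials of degree $2k+1$. Hence
\begin{equation}\label{eq:key}
\delta_kI_k\in\mbQ[w_1,w_2,w_3,\eps],
\end{equation}
and $\delta_k$ is a homogeneous rational function of degree $1-2k$. It does not depend on $\eps$. We use two properties of $I_k$.

First, only powers $\psi^j$ with $j\le k-1$ contribute, and a term $\lambda_i\psi^j$ coming from $\Lambda(w_1)/(w_1-\psi)$ carries $w_1^{k-1-i-j}$ with $i+j\le k-1$. So $I_k$ is a polynomial, and
$$
I_k|_{w_1=0}=(\eps_2\eps_3\eps_4\eps_5)^k\int_{\oM_{k,1}}\ch_{2k-1}\frac{\Lambda(1)}{1-\psi}.
$$
Differentiate the genus $k$ term of \eqref{eq:pole} with respect to $r_k$ at $r=0$ and take the residue at $\eps=0$. This shows that the last integral equals $b_k\ne0$.

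Second, the lowest coefficient of $I_k$ as a polynomial in $\eps$ is a non-zero monomial in $w_1,\ldots,w_4$. For $k=1$ we have $I_1=\eps\eps'w_2w_3/24$. For $k\ge2$, Mumford's relations give $\ch_{2k-1}\lambda_k=\ch_{2k-1}\lambda_{k-1}=0$, and so
$$
I_k=(-1)^k\eps^2\,(2k-2)\frac{\hbar^k}{w_1^2}\int_{\oM_k}\ch_{2k-1}\lambda_{k-2}+O(\eps^3).
$$
The integral of $\lambda_k\lambda_{k-1}\lambda_{k-2}$ is non-zero \cite{FP}.

By \eqref{eq:key} and the second property, $\delta_k$ can have poles only along the hyperplanes $w_i=0$. By the first property it has no pole along $w_1=0$. Condition \eqref{eq:conj} is symmetric, so the same argument applies to any ordered pair of indices in place of $(1,4)$. Thus $\delta_k$ is a polynomial of negative degree, a contradiction. This proves \eqref{eq:conj} over $F$ for the true parameters. It also proves \eqref{eq:one}.

Let $K_j$ be the part of $K$ of degree $j$. Equation \eqref{eq:conj} for $i=1$ expresses $\int\{e^{u/w_1},K_j\}_0$ through the lower parts of $K$, with coefficients in $\mbQ[w][1/w_1]$. Up to a rescaling of $u$, we have to invert the map $K_j\mapsto\int\{e^u,K_j\}_0$. It is defined over $\mbQ$ and is injective: after the substitution $v=e^u-1$ this is the statement that the Hopf equation has no conserved functionals of positive degree \cite[Lemma~2.5]{Bur15}. So $K$ is unique and is defined over $\mbQ[w][1/w_1]$. In the same way it is defined over $\mbQ[w][1/w_2]$, hence over $\mbQ[w]$.\qed

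\subsection{Proof of Theorem \ref{thm:main}}

By Theorem~\ref{thm:hier}, Proposition~\ref{pr:2} applies to the true parameters with any non-zero complex $w_i$. The points $(w_1,w_2,w_3,\eps)$ of Proposition~\ref{pr:3} are Zariski dense, so it is enough to prove the formulas at these points.

There the insertion of $y=1/\eps_i$, $i\le3$, is the operator $[z^{m_i}]\widehat X_i(z)$. The insertion of $1/\eps_4$ replaces $\Psi$ by $\Psi'$. We put the operator $G'(1/\eps_5)[1]$ on the left. After setting $q=0$ it acts, for degree reasons, as a multiple of $p_1$. Divide each insertion by its one-point value $H_i$, so that this multiple becomes $f_4(t)p_1/w$.

Now apply Wick's theorem. The result is a ratio of finite sums of exponentials, and we may put $t=1$. Let $P=[w_1][w_2][w_3]$. The contraction of $\widehat X_i$ and $\widehat X_j$ is $\Gamma_{ij}$. The contractions of $\widehat X_i(z)$ with $f_4(1)q_1/w$ and with $f_4(1)p_1/w$ are $Pz/[w_i]$ and $P/([w_i]z)$. The contraction of the last two operators is $P/[w_4]$.

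Write $h_I=H_I/\prod_{i\in I}H_i$. With no vertex operators we get $h_{45}=P/[w_4]$, which is the formula for two points. In general we get, for every $J\subset\{1,2,3\}$,
$$
\sum_{J=J_1\sqcup\ldots\sqcup J_l}\ \prod_{s=1}^l\Big(h_{J_s}+\frac\alpha Ph_{J_s4}+\frac\beta Ph_{J_s5}+\frac{\alpha\beta}{P^2}h_{J_s45}\Big)=\Big\langle\prod_{i<j\in J}\Gamma_{ij}\Big\rangle_J,
$$
where the sum is over set partitions. Inverting this relation, we see that the left-hand side of Proposition~\ref{pr:3} equals
$$
h_{123}+\frac\alpha Ph_{1234}+\frac\beta Ph_{1235}+\frac{\alpha\beta}{P^2}h_{12345}.
$$
This gives the remaining three formulas.\qed

\subsection{Proof of Corollary \ref{cor:Ahat}}

We have $[\eps_i]/[\eps_i-\psi]=1+\gamma_i\psi+(\gamma_i^2-\frac18)\psi^2+\ldots$ and $\int_{\oM_{0,5}}\widehat A=\frac38$. So for $n\ge3$ Theorem~\ref{thm:main} reads
$$
h_I=\big([\eps_1]\cdots[\eps_5]\big)^{n-1}\int_{\oM_{0,n}}\frac{\widehat A(T\oM_{0,n})}{\prod_{i\in I}[\eps_i][\eps_i-\psi_i]}.
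$$
Both sides of the corollary are sums over the same trees. A vertex with the set of directions $I$ contributes $H_I$ on the left and $h_I$ on the right; this includes $n=1,2$. A line with normal bundle $N$ contributes the product of $1/a$ on the left and of $1/[a]$ on the right, over the weights $a$ of the virtual representation $H^0(N)-H^1(N)$.

It remains to multiply the two series $H_i$ at the ends of a line. A summand $\cO(k)$ of $N$ has the weights $\eps_j$ and $\eps_j-k\eps_i$ there, and the tangent weights are $\pm\eps_i$. By \eqref{eq:onezeta}, for $k\ge-1$ it contributes $\{\sum_{l=0}^k\cosh(\eps_j-l\eps_i)x\}_\zeta$ to the logarithm of the product. For $k<-1$ it contributes minus the same sum over $k<l<0$. Hence the product equals $\prod a/[a]$, as required.\qed

\section{Proof of Proposition \ref{pr:1}}\label{sec:p1}

Put $y_i=1/w_i$. At $\kappa=0$ we have $\hbar^{1/2}=w_1w_2$ and $f_i(x)=S(y_i\hbar^{1/2}x)$. So, by \eqref{eq:free}, equation \eqref{eq:conj} holds modulo $\kappa$ with $r=0$ and $K=0$. Denote the common value by $A_i$. Suppose that $r$ and $K$ are divisible by $\kappa$ and
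$$
e^{-\{\cdot,K\}}\int X_i-\int G(y_i)=\kappa^j\Delta_i+O(\kappa^{j+1}).
$$
By Lemmas~\ref{lem:form} and~\ref{lem:comm} and by \eqref{eq:BR}, the functionals $\Delta_i$ have only terms of positive even degree, and at $\kappa=0$
\begin{equation}\label{eq:cocycle}
\{\Delta_i,A_l\}=\{\Delta_l,A_i\},\qquad \d_u\Delta_i=y_i\Delta_i.
\end{equation}
The derivatives $\Delta_i^{(k)}:=\d_{r_k}\int G(y_i)|_{r=0}$ have the same properties. It is enough to show that
\begin{equation}\label{eq:goal}
\Delta_i=\{A_i,L\}+\sum_{k\ge1}\rho_k\Delta_i^{(k)}
\end{equation}
for some constants $\rho_k$ and some $L\in\cL$ with $\d_uL=0$. Indeed, we can then replace $L$ by its odd part and correct $r$ and $K$ in the order $\kappa^j$. For the rest of the section $\kappa=0$.

\subsection{Fermions}

The boson-fermion correspondence \cite{Kac} identifies $\cA$ with the completed charge zero part of the algebra generated by two fermions $\chi,\chi^*$, where $u=\hbar^{1/2}\chi\chi^*$. Represent $\d^k\chi$ by $\xi^k$ and $\d^k\chi^*$ by $(-\eta)^k$. Then $\cL=\prod_{m\ge1}\cL_m$, where $\cL_m$ consists of those elements of the regular local ring
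$$
\cO_m:=\mbQ(w_1,w_2)[[\xi_1,\ldots,\xi_m,\eta_1,\ldots,\eta_m]]/(Q_1),\qquad Q_k:=\sum_j(\xi_j^k-\eta_j^k),
$$
that are skew-symmetric in the $\xi_j$ and in the $\eta_j$. The anticommutation relations give two facts.

\begin{itemize}
\item The bracket with $\phi(\xi)\in\cL_1$ acts on $\cL_m$ as the multiplication by $\sum_j(\phi(\xi_j)-\phi(\eta_j))$, up to a fixed non-zero constant.
\item On $\cL_m$ we have $\d_u=\hbar^{-1/2}\tau+\pi$. Here $\tau=\sum_j(\d_{\xi_j}+\d_{\eta_j})$, and $\pi\colon\cL_m\to\cL_{m-1}$ is a constant multiple of the restriction to $\xi_m=\eta_m=0$. On $\cL_1$ it vanishes.
\end{itemize}
By the bosonization formula, the integral of \eqref{eq:free} is the element $y\hbar^{1/2}e^{y\hbar^{1/2}\xi}$ of $\cL_1$. So the bracket with $A_i$ acts on $\cL_m$ by a series $D_i$, which is a non-zero constant times
$$
Q_2+\tfrac13y_i\hbar^{1/2}Q_3+\ldots,
$$
and $\tau D_i=y_i\hbar^{1/2}D_i$. The first equation in \eqref{eq:cocycle} becomes $\Delta_iD_l=\Delta_lD_i$ in each $\cO_m$.

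\subsection{Components with $m\ge3$}

The form $Q_2$ has rank $2m-2\ge4$ in $\cO_m$, so $D_1$ is irreducible. It does not divide $D_2$. Otherwise, since $y_1\ne y_2$, the form $Q_2$ would divide $Q_3$, and the point $\xi=(1,5,6,0,\ldots)$, $\eta=(2,3,7,0,\ldots)$ shows that it does not. Hence the $m$-th component of $\Delta_i$ is $L_mD_i$, where $L_m\in\cL_m$ is independent of $i$.

\subsection{The component with $m=2$}

Here $Q_2=2(\xi_1-\eta_1)(\xi_1-\eta_2)$ and $D_i/Q_2$ is a unit. So the second component of $\Delta_i$ is $\phi D_i/Q_2$ for some $\phi\in\cL_2$ independent of $i$. Since $\tau Q_2=0$, the second equation in \eqref{eq:cocycle} gives $\tau\phi=-\hbar^{1/2}Q_2\,\pi(L_3)$. Therefore the restriction of $\phi$ to $\eta=\xi$ is translation invariant. It is also symmetric and vanishes for $\xi_1=\xi_2$. So it is a series in $(\xi_1-\xi_2)^2$ without a constant term.

Let us compute this restriction for $\Delta_i^{(k)}$. The functional $\int G_1|_{r=0}=\int u^3/6$ acts by a multiple of $Q_2$, and $\int G_1$ commutes with $\int G(y)$. So in this case $\phi$ is a non-zero multiple of the second component of $\d_{r_k}\int G_1|_{r=0}$. By a dimension count, the dilaton equation and \eqref{eq:bk}, this functional is a non-zero multiple of $\int uu_{2k}$. Its second component is proportional to $(\xi_1-\eta_1)^{2k}-(\xi_1-\eta_2)^{2k}$, and the restriction is a non-zero multiple of $(\xi_1-\xi_2)^{2k}$.

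Thus, after subtracting a sum $\sum\rho_k\Delta_i^{(k)}$, we may assume that $\phi$ vanishes for $\eta=\xi$. By skew-symmetry it is then divisible by $Q_2$.

\subsection{The component with $m=1$}

We now have $\Delta_i=\{A_i,L\}+E_i$ with $E_i\in\cL_1$. By \eqref{eq:cocycle},
$$
\{A_i,\d_uL\}=-(\d_u-y_i)E_i.
$$
The left-hand side has no component in $\cL_1$, and the right-hand side lies in $\cL_1$. So both vanish. Hence $E_i$ is a multiple of $A_i$, and it is zero because $\Delta_i$ has no terms of degree $0$. Also $\d_uL\in\cL_1$. The operator $\d_u$ is surjective on $\cL_1$, so we can achieve $\d_uL=0$ by adding to $L$ an element of $\cL_1$. This proves \eqref{eq:goal} and the proposition.\qed

\section{Proof of Proposition \ref{pr:2}}\label{sec:p2}

We conjugate the vector $R\cV$ by the gauge and show that the result and $\Psi$ both have a property that determines a vector uniquely. Throughout the section $y=m/\eps$ and $s=yw$.

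\subsection{Conjugation}

Let $U$ be the exponential of $\overline{K^\eps}/(t\hbar)$, with the constant term of the exponent removed. This operator preserves the degree, and the exponent is $O(t^2)$. Since $K$ does not depend on $u$, we have $\{P,K\}^\eps=\{P^\eps,K^\eps\}$. By Lemma~\ref{lem:form}, $G^\eps=G$. So \eqref{eq:wick} and Lemma~\ref{lem:cap} give
\begin{equation}\label{eq:modes}
G'(y)[m]=y\,(U^{-1}R)\,p_m\,(U^{-1}R)^{-1}.
\end{equation}

Let $\cR$ be the space of functions of $m$ of the form
$$
\frac{m^2P(m)}{(m+1)\cdots(m+N)},\qquad P\in F(\eps)[m],\quad N\ge0.
$$
We call a series $\Phi$ \emph{admissible} if $\Phi|_{q=0}=1$, $\log\Phi\in t^{-2}F[\eps][[t,q]]$, and in the series
$$
\rho_\Phi(m):=\binom sm^{-1}\frac{G'(y)[m]\,\Phi}\Phi-1,\qquad m\ge1,
$$
the coefficient of $t^0q^0$ is zero and all coefficients belong to $\cR$.

The series $\Phi=U^{-1}R\cV$ is admissible. Indeed, the condition on $\log\Phi$ holds for $R\cV$. It is preserved by $U^{-1}$, because $U$ is the exponential of an operator in $q_a$ and $t^2\d/\d q_a$ that is polynomial in $\eps$. By \eqref{eq:V},
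$$
yp_m\cV=\binom sm(1+\rho(m))\cV,
$$
where the coefficients of $\rho(m)$ are stable integrals, which are polynomials in $y$ divisible by $y^2$, and multiples of the unstable terms $m^2/(m+a)$. By \eqref{eq:modes},
\begin{equation}\label{eq:rho}
(1+\rho_\Phi(m))\Phi=U^{-1}R\,(1+\rho(m))\cV,
\end{equation}
and $U^{-1}R$ does not depend on $m$.

\subsection{Uniqueness}

\begin{lemma}\label{lem:unique}
There is at most one admissible series.
\end{lemma}
\begin{proof}
Let $\Phi$ be admissible and let $v(z)$ be the coefficient of $t^0q^0$ in $\sum_{a>0}z^ap_a\log\Phi$. The same coefficient of $\rho_\Phi$ vanishes, that is, $[z^m]e^{yv}=\binom sm$ for all $m$. By induction on $m$ this gives $v=w\log(1+z)$.

Let $\Phi_1\ne\Phi_2$ be admissible. In $\log\Phi_1-\log\Phi_2$ take the terms with the lowest power $t^j$ and, among them, the terms $\Delta$ with the lowest number $n$ of factors $q_a$. We have just seen that $(j,n)\ne(-2,1)$. Hence the part of $\rho_{\Phi_1}-\rho_{\Phi_2}$ with $t^{j+2}$ and $n-1$ factors $q_a$ is linear in $\Delta$. It equals
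$$
y\binom sm^{-1}[z^m](1+z)^s\sum_{a\ge1}\hbar az^a\frac{\d\Delta}{\d q_a}.
$$
Take the coefficient of a monomial in $q$ for which the last sum gives a non-zero series $\sum_{a\ge1}\delta_az^a$, $\delta_a\in F[\eps]$. We get
$$
\sum_{a\ge1}\delta_a\,\frac{m(m-1)\cdots(m-a+1)}{(s-m+1)\cdots(s-m+a)}\in m^{-1}\cR.
$$
Expand this in powers of $\eps$, remembering that $s=mw/\eps$. The $a$-th summand is $O(\eps^a)$, and its coefficients are polynomials in $1/m$. A function from $m^{-1}\cR$ has coefficients that are regular and vanish at $m=0$. So the sum is zero for all $m\ge1$. By induction on $m$, all $\delta_m$ vanish, a contradiction.
\end{proof}

\subsection{A residue}

Let $b_0(x):=f_4(\d_x)^{-1}w\log x$. For $P\in\cA_{j/w}$ with an integer $j\ge1$, the substitution $u\mapsto u+b_0$ turns $P$ into a Laurent series $P^{b_0}$ in $x$, with finitely many terms for each degree of $P$. The residue $\Res_xP^{b_0}(x)$, where $u(x)=\sum u_ix^i/i!$, belongs to $\cA_{j/w}$.

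\begin{lemma}\label{lem:res}
If $P=G'(j/w)$, $j\ge1$, then $\Res_xP^{b_0}(x)=0$.
\end{lemma}
\begin{proof}
Let $O_P$ be the operator $Q\mapsto\Res_xP^{b_0}(x)Q(0)$, where the product is computed by Wick's rule. The residue in the lemma is $O_P(1)$. The operator $O_P$ depends only on $\int P$. A shift of $u$ by a function does not change the contractions, so $[O_P,O_Q]=O_{P_{(0)}Q}$.

We have $X_4^{b_0}=xX_4$. So $O_{X_4}=(X_4)_{(1)}$, and this operator kills $1$. By \eqref{eq:conj}, the functionals $\int P$ and $\int X_4$ commute. Therefore $(X_4)_{(1)}O_P(1)=0$.

It remains to check that $(X_4)_{(1)}$ is injective on $\cA_{j/w}$. It does not lower the degree, and its degree-preserving part is
$$
\frac\hbar w\sum_{i\ge0}(i+1)\,\d^i(e^{u/w})\frac\d{\d u_i}.
$$
This operator sends $e^{ju/w}\prod_{i\ge1}u_i^{n_i}$ to $\hbar w^{-2}\big(j+\sum(i+1)n_i\big)e^{(j+1)u/w}\prod u_i^{n_i}$ plus terms with more factors $u_i$. The coefficient is non-zero.
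\end{proof}

\subsection{The series $\Psi$ is admissible}

Let $u_-=\sum_{a>0}q_az^{-a}$ and $b=f_4(\d_x)^{-1}w\log(1+z)$. Then
\begin{equation}\label{eq:Q}
\Psi^{-1}\widehat{G'(y)^\eps}(z)\Psi=(\sN G'(y)^\eps)(u_-+b)=:(1+z)^sQ,
\end{equation}
where the left-hand side is a series in $q$. Each coefficient of $Q$ with respect to $t$ and $q$ is a polynomial in $y$ and a rational function of $z$, with poles only at $0$ and $-1$. We have $1+\rho_\Psi=T(Q)$, where $T(Q):=\binom sm^{-1}[z^m](1+z)^sQ$. Explicitly,
\begin{equation}\label{eq:T}
T(z^{-N})=\frac{(s-m)_N}{(m+1)\cdots(m+N)},\qquad T\big((1+z)^{-N}\big)=\frac{(s-m)_N}{(s)_N},
\end{equation}
where $(a)_N=a(a-1)\cdots(a-N+1)$. So the coefficients of $\rho_\Psi$ are rational in $m$ and regular at $m=0$. They have at most simple poles at $m=-1,-2,\ldots$ and at $s=1,2,\ldots$. The coefficient of $t^0q^0$ is zero.

Consider the point $s=j\ge1$. By \eqref{eq:T}, the residue of $T((1+z)^{-N})$ with respect to $s$ is
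$$
\frac{(j-m)_{j+1}}{j!}\,\Res_{z=-1}(-z)^{-m-1}(1+z)^{j-N}dz.
$$
Hence the residue of $T(Q)$ is a multiple of $\Res_{z=-1}(-z)^{-m-1}(1+z)^jQ\,dz$, taken at $y=j/w$. Put $z=-e^{tx}$, so that $(-z)^{-m}=e^{-y\eps tx}$. By \eqref{eq:Q}, up to a constant this is the residue at $x=0$ of $\sN G'(j/w)$ evaluated at the function $u_-+b-\eps tx$. This function is $b_0$ plus a function that is regular at $x=0$. The operator $\sN$ commutes with $\d$ and with the shift by $b_0$. So the residue vanishes by Lemma~\ref{lem:res}.

Finally, $G'(y)=1+y(u+\d P)+O(y^2)$ with $P\in\cA_0$. Therefore $Q=1+y\,z\d_zQ'+O(y^2)$, where $Q'$ is a function of the same type as $Q$. We have
$$
T(z\d_zQ')=mT(Q')-sT\Big(\frac{zQ'}{1+z}\Big)=O(m).
$$
So $\rho_\Psi=O(m^2)$, and $\Psi$ is admissible.

\subsection{End of the proof}

By Lemma~\ref{lem:unique}, $U^{-1}R\cV=\Psi$. The operator $U^{-1}R$ does not change the constant term of a series. So the first formula of the proposition follows from \eqref{eq:V} and \eqref{eq:modes}.

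Both sides of \eqref{eq:rho} are rational in $m$, and we evaluate them at $y=1/\eps'$, that is, at $s-m=1$. Applying $B$ to the right-hand side and putting $q=0$, we get $H^\bullet(y_1,\ldots,y_n,1/\eps')$. On the left-hand side, \eqref{eq:T} shows that $T(Q)=Q_0+Q_1/s$, where $Q=Q_0+Q_1z^{-1}+\ldots$ at $z=\infty$. Equivalently, $sT(Q)$ is the coefficient of $z^{s-1}$ in the expansion of \eqref{eq:Q} at infinity. There
$$
u_-+b=w\log z+\Big(q_1+\frac w{f_4(t)}\Big)z^{-1}+O(z^{-2}).
$$
So this coefficient is $q_1+w/f_4(t)$ times a scalar, and the left-hand side of \eqref{eq:rho} is a scalar multiple of $\Psi'$. The case $n=0$ shows that the scalar is $H(1/\eps')$.\qed

\section{Proof of Proposition \ref{pr:3}}\label{sec:p3}

Put $z_i=e^{x_i}$, $x_{ij}=x_i-x_j$ and $v_{ij}=(w_i+w_j)/2$. Always $\{i,j,k\}=\{1,2,3\}$, and rational functions are expanded in the region $|z_1|\ll|z_2|\ll|z_3|$. We have
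$$
\Gamma_{ij}=\frac{[x_{ij}+v_{ij}+w_k][x_{ij}-v_{ij}-w_k]}{[x_{ij}+v_{ij}][x_{ij}-v_{ij}]}=1+\frac{[w_k][w_4]}{[w_i+w_j]}\big(\gamma(x_{ij}-v_{ij})-\gamma(x_{ij}+v_{ij})\big).
$$

\subsection{Partial fractions}

\begin{lemma}
We have $\Gamma_{12}\Gamma_{13}\Gamma_{23}-\Gamma_{12}-\Gamma_{13}-\Gamma_{23}+2=[w_4]^2W$, where
$$
W:=\sum_{i=1}^3\sum_\pm\gamma(x_{ij}\mp v_{ij})\gamma(x_{ik}\mp v_{ik})-\frac12.
$$
\end{lemma}
\begin{proof}
Both sides are rational in $z_3$, have simple poles and vanish at $z_3=0,\infty$. By symmetry it is enough to compare the residues at $x_{13}=v_{13}$. Put $x=x_{12}-w_1/2$. At the pole, two factors of $\Gamma_{12}\Gamma_{23}$ cancel, and
$$
\Gamma_{12}\Gamma_{23}-1=\frac{[w_4][w_1+w_3]}{[x-w_2/2][x+w_2/2]}.
$$
So both residues equal $[w_4]^2\big(\gamma(x-w_2/2)-\gamma(x+w_2/2)\big)$.
\end{proof}

\subsection{Separation of variables}

We have
$$
\frac{\omega_i(e^{w_i/2}z)}{\omega_i(e^{-w_i/2}z)}=\frac{e^{-\eps_5/2}+e^{\eps_4/2}z}{e^{\eps_5/2}+e^{-\eps_4/2}z}.
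$$
Multiply all $z_i$ by $[\eps_5]/[\eps_4]$, and absorb this factor and its inverse into $\alpha$ and $\beta$. Then
$$
\omega_i(e^{\pm w_i/2}z)=\widetilde\omega_i(z)\,(s_0\pm d_0/2),\qquad s_0:=\gamma_4z+\gamma_5,\qquad d_0:=z-1,
$$
for some series $\widetilde\omega_i$. Let $E_i(\phi):=\CT(\widetilde\omega_i\phi)/\CT\omega_i$. A constant term does not change when $z$ is rescaled. Applying this to $\omega_i$ and $\omega_i/z$, we get $E_i(s_0)=1$ and $E_i(d_0)=E_i((s_0-\gamma_id_0)/z)=0$. With $\nu:=\gamma_4+\gamma_5=[w_4]/([\eps_4][\eps_5])$ this means
\begin{equation}\label{eq:moments}
E_i(1)=E_i(z)=\frac1\nu,\qquad (\gamma_i+\gamma_5)E_i(z^{-1})=\frac{\gamma_i-\gamma_4}\nu.
\end{equation}

Now include the factors with $\alpha$ and $\beta$. Put
$$
\theta:=\alpha z-\beta/z,\qquad s:=s_0+\theta d_0/4,\qquad d:=d_0+\theta s_0,\qquad F_i(\phi):=\Big(1-\frac{\alpha\beta}4\Big)E_i\big(e^{\gamma_i(\alpha z+\beta/z)}\phi\big).
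$$
Since $e^{\pm\theta/2}(s_0\pm d_0/2)=(1-\alpha\beta/4)(s\pm d/2)$, the shift $x_i\mapsto x_i\pm w_i/2$ turns the average over $z_i$ into $\phi\mapsto F_i((s\pm d/2)\phi)$. In particular, $F_i(d)=0$.

In the term of $W$ with the index $i$, shift $x_i$ by $\pm w_i/2$ and $x_j,x_k$ by $\mp w_j/2,\mp w_k/2$. This removes $v_{ij}$ and $v_{ik}$. Write $\gamma_{ij}=\gamma(x_{ij})$, $s_i=s(z_i)$, $d_i=d(z_i)$. The two signs together give
$$
\gamma_{ij}\gamma_{ik}\Big(s_id_jd_k+2s_1s_2s_3-\tfrac12(s_1d_2d_3+d_1s_2d_3+d_1d_2s_3)\Big).
$$
By the residue theorem,
\begin{equation}\label{eq:resid}
\sum_i\gamma_{ij}\gamma_{ik}=\frac14,\qquad \sum_i\gamma_{ij}\gamma_{ik}\gamma(x_i-x)=\prod_i\gamma(x_i-x).
\end{equation}
The first identity and $F_i(d)=0$ give
\begin{equation}\label{eq:W}
\langle W\rangle_{123}=F_1F_2F_3\Big(d_1d_2d_3\sum_i\gamma_{ij}\gamma_{ik}\frac{s_i}{d_i}\Big).
\end{equation}

\subsection{Evaluation}

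One checks that
$$
d=(\lambda z-\mu)(1+\gamma_4\alpha z)(1+\gamma_5\beta/z),\qquad \lambda=1+\nu\alpha+\gamma_4^2\alpha\beta,\quad \mu=1+\nu\beta+\gamma_5^2\alpha\beta.
$$
Let $\xi=\mu/\lambda$. Then $s/d=r\,\gamma(x-\log\xi)+c_0+c_1z+c_{-1}z^{-1}$ for some constants $r$ and $c_l$. The sum $\sum_i\gamma_{ij}\gamma_{ik}z_i^l$, $|l|\le1$, is a multiple of $z_1^l+z_2^l+z_3^l$. So the constants $c_l$ do not contribute to \eqref{eq:W}, again because $F_i(d)=0$. By \eqref{eq:resid},
$$
\langle W\rangle_{123}=r\,M_1M_2M_3,\qquad M_i:=F_i\big(d\,\gamma(x-\log\xi)\big)=\mu F_i\big((1+\gamma_4\alpha z)(1+\gamma_5\beta/z)\big).
$$
From \eqref{eq:moments} we get
$$
\log(\nu M_i)=(\gamma_i+\gamma_4)\alpha+(\gamma_i+\gamma_5)\beta+\big(\nu\gamma_i+\nu^2-\gamma_4\gamma_5-\tfrac14\big)\alpha\beta.
$$
The number $1/r$ is the value at $z=\xi$ of
$$
z\d_z\log\frac{s+d/2}{s-d/2}=\frac{(1+\gamma_5v)(1-\gamma_4v)}{\nu(1-v^2/4)}+\alpha z+\frac\beta z,\qquad v:=\frac{d_0}{s_0}.
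$$
At this point $v=\beta-\alpha$ and $\alpha z+\beta/z=\alpha+\beta+2\nu\alpha\beta$. Hence
$$
\log(\nu/r)=2\gamma_4\alpha+2\gamma_5\beta+\big(2\nu^2-2\gamma_4\gamma_5-\tfrac12\big)\alpha\beta.
$$
Adding up and exponentiating, we obtain
$$
\nu^2\langle W\rangle_{123}=1+(\sigma+\gamma_4)\alpha+(\sigma+\gamma_5)\beta+\big((\sigma+\nu)^2-\tfrac14\big)\alpha\beta.
$$
Since $[w_4]/\nu=[\eps_4][\eps_5]$, undoing the rescaling of $\alpha$ and $\beta$ gives the proposition.\qed

\appendix

\section{Proof of Lemma \ref{lem:form}}

Let $\sE=\sum u_i\d/\d u_i$. The following statement uses the lexicographic argument of \cite{LZ} and \cite[Section~2.3]{Bur15}.

\begin{lemma}\label{lem:lex}
Let $Z=e^{yu}P$, where $P\in y^2F[y][u_1,u_2,\ldots]$ has degree $k$. Suppose that, for an integer $l\ge k$ and some $Y\in\cA$ independent of $y$,
$$
\d(\sE+l)Z=y\{Z,u^3/6\}_0+y\{e^{yu},Y\}_0.
$$
Then $Z=0$ and $\d\frac{\delta Y}{\delta u}=0$.
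\end{lemma}
\begin{proof}
After division by $e^{yu}$ the equation becomes
$$
\d(\sE+l)P+y\big(u_1(\sE+l+1)-M\big)P=y^2\,\d\frac{\delta Y}{\delta u},\qquad M:=\sum_{i\ge1}\big(\d^i(uu_1)-uu_{i+1}\big)\frac\d{\d u_i}.
$$
If $P\ne0$, then its top coefficient in $y$ is killed by $u_1(\sE+l+1)-M$. Let $u_\lambda$ be the lexicographically highest monomial of that coefficient. Suppose it has $n$ factors, $n_1$ of which are equal to $u_1$. Then $Mu_\lambda$ is $(k+n-n_1)u_1u_\lambda$ plus lower monomials. So $u_1u_\lambda$ appears with the factor $l+1-k+n_1>0$, a contradiction.
\end{proof}

The genus $g$ part of $G(y)$ is a sum of terms $t^{2g-k}Z$, where $Z$ has degree $k\le2g$. The genus $0$ part is $e^{yu}$. For $g\ge1$, the string equation shows that $Z$ has the form required in Lemma~\ref{lem:lex}.

Suppose that a term with $k<2g$ occurs, and take one with the smallest $g$. Consider the terms of the recursion \eqref{eq:BR} that have degree $k+1$ and carry $t^{2g-k}$. On the right-hand side they come from a single contraction with a genus $0$ term. We get the equation of Lemma~\ref{lem:lex} with $l=2g-1$ and $Y=[y^3]Z$. So $Z=0$, and $G(y)$ does not depend on $t$. In particular, $D$ acts on $G(y)$ as the weight operator $L_0=\hbar^{-1}(u^2/2)_{(1)}$.

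The class $\DR_g(0,a_1,\ldots,a_n)\Omega_g$ is a pull-back, so $\d_u\int G_1=\int G_0=\int u^2/2$. Hence $\int G_1$ has a density $h\in u^3/6+\cA_0$. Let $N=\d/\d u_1$. From $[N,\d]=\d_u$ we get
$$
N\{G,h\}=\{NG,h\}+\{G,Nh\}+L_0G,\qquad N\d(D-1)G=\d N(D-1)G+yDG.
$$
So the recursion implies
$$
\d N(D-1)G=y\{NG,h\}+y\{G,Nh\}.
$$
Take the smallest $g$ for which the genus $g$ part $Z$ of $NG$, or the integral of the genus $g$ part $Y$ of $Nh$, is non-zero. In genus $g$ we obtain the equation of Lemma~\ref{lem:lex} with $l=2g$ and $k=2g-1$. Hence $Z=0$ and, since $Y$ has positive degree, $\int Y=0$. This contradiction shows that $NG=0$.\qed

\end{document}
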